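\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\dB}{\mathbf{dB}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\cvx}{\mathrm{cvx}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{A Global Nonlinear Brascamp--Lieb Inequality for Tame Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global, endpoint, nonlinear Brascamp--Lieb and Kakeya--Brascamp--Lieb inequalities for all maps and sets definable in an o-minimal structure. In particular, a definable Lipschitz datum satisfies the global inequality if and only if the constants of its linearisations are bounded. The part played by B\'ezout's theorem for algebraic data is taken by a uniform bound for the Monge--Amp\`ere mass of a convex function along a definable set.
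\end{abstract}

\section{Introduction}
\subsection{Linear Brascamp--Lieb Inequalities}
Let $L_j:\R^n\to\R^{n_j}$ be linear maps and let $p_j\in(0,1]$, for $j\in\{1,...,m\}$. The \emph{Brascamp--Lieb constant} $\BL(\bL,\bp)$ is the least $C\in(0,\infty]$ such that
\begin{align*}
\int_{\R^n}\prod_{j=1}^m(f_j\circ L_j)^{p_j}\leq C\prod_{j=1}^m\left(\int_{\R^{n_j}}f_j\right)^{p_j}
\end{align*}
for all non-negative Borel functions $f_j$. The inequalities of H\"older, Young, and Loomis and Whitney are all of this form. Two theorems govern the linear theory.

\begin{thm}[Lieb \cite{lieb}]
The constant is determined by gaussians. That is,
\begin{align}
\BL(\bL,\bp)^2=\sup\frac{\prod_{j=1}^m(\det A_j)^{p_j}}{\det\left(\sum_{j=1}^mp_jL_j^*A_jL_j\right)},\label{eq:lieb}
\end{align}
where the supremum is over all positive definite $n_j\times n_j$ matrices $A_j$.
\end{thm}

\begin{thm}[Bennett, Carbery, Christ, Tao \cite{bcct}]
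The constant $\BL(\bL,\bp)$ is finite if and only if
\begin{align}
\sum_{j=1}^mp_jn_j=n\label{eq:scal}
\end{align}
and $\dim W\leq\sum_jp_j\dim L_jW$ for every subspace $W\leq\R^n$.
\end{thm}

Finiteness forces each $L_j$ to be surjective and the combined map $(L_1,...,L_m)$ to be injective.

\subsection{Nonlinear Brascamp--Lieb Inequalities}
We now replace the $L_j$ by nonlinear maps $B_j:M\to\R^{n_j}$, where $M\subset\R^n$ is open, and ask when
\begin{align}
\int_M\prod_{j=1}^m(f_j\circ B_j)^{p_j}\leq C\prod_{j=1}^m\left(\int_{\R^{n_j}}f_j\right)^{p_j}.\label{eq:global}
\end{align}
The subject began with the nonlinear Loomis--Whitney inequality of Bennett, Carbery and Wright \cite{bcw}, and the local problem is now settled for smooth maps.

\begin{thm}[Bennett, Bez, Buschenhenke, Cowling, Flock \cite{bbbcf}]
Let the $B_j$ be $C^2$ submersions near $x_0$ and let $\epsilon>0$. Then \eqref{eq:global} holds with $C=(1+\epsilon)\BL(\dB(x_0),\bp)$ when $M$ is a small enough neighbourhood of $x_0$.
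\end{thm}

Much less is known when $M$ is unbounded or the maps have singularities. There are results for maps homogeneous of degree one \cite{bbg} and for three maps of Loomis--Whitney type \cite{ks}. Using a nonlinear form of Ball's inequality, Duncan \cite{ball} showed that \eqref{eq:global} survives bounded perturbations of the maps, and she raised the problem of finding a general global theory. The broadest class treated so far is that of algebraic maps, for which we quote a special case.

\begin{thm}[Duncan \cite{alg}]\label{algthm}
If the $B_j$ are polynomial maps on $\R^n$, then
\begin{align*}
\int_{\R^n}\prod_{j=1}^mf_j(B_j(x))^{p_j}\frac{dx}{\BL(\dB(x),\bp)}\leq C\prod_{j=1}^m\left(\int_{\R^{n_j}}f_j\right)^{p_j},
\end{align*}
where $C$ depends only on the dimensions, the exponents and the degrees.
\end{thm}

This rests on the Kakeya--Brascamp--Lieb inequalities for varieties of Zhang \cite{zhang} and Zorin-Kranich \cite{zk}, and so on Guth's polynomial method \cite{guth}.

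Some global hypothesis is unavoidable. On $\mathbb{C}\times\R$, take $m=3$, $p_j=1/2$ and
\begin{align*}
B_j(z,t)=z-e^{i(t+2\pi j/3)}.
\end{align*}
These maps are real-analytic and have bounded derivatives of every order. Their kernels are linearly independent, and $\BL(\dB,\bp)$ is a finite constant. Yet if each $f_j$ is the indicator of the disc of radius $2$, then the integrand in \eqref{eq:global} equals $1$ on an infinite cylinder.

The obstruction here is that the fibres wind infinitely often. We shall show that it is enough to exclude such oscillation, in the standard sense of o-minimal geometry. This admits all maps built from polynomials, $\exp$, $\log$, real powers and restricted analytic functions by composition, by solving equations and by distinguishing cases. No bound on second derivatives is needed.

\subsection{Transport and Tame Geometry}
The polynomial method does not extend to this class. It needs a curve to meet a hypersurface of degree $d$ in $O(d)$ points. By counting coefficients, a transcendental arc in the plane meets some curve of degree $d$ in about $d^2/2$ points.

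We use mass transport instead. Barthe \cite{barthe} proved the linear inequality in this way. Recently He and Jian \cite{hj} and, independently, Brazitikos and Carbery \cite{bc} used transport to prove endpoint Kakeya--Brascamp--Lieb inequalities for curved fibres. The former build on Serre's compensated integrability \cite{serre}. Their results are the closest to ours, and the way we pass from convex functions to multilinear inequalities is taken from them and from Barthe.

The central quantity in \cite{hj,bc} is
\begin{align}
\int_S\det\left(D^2\phi(y)|_{T_yS}\right)d\Hm^k(y),\label{eq:MA}
\end{align}
where $\phi$ is convex and $S$ is a $k$-dimensional fibre. For a bounded piece of $S$ with bounded curvature, He and Jian estimate \eqref{eq:MA} by adding a quadratic function to $\phi|_S$. Our sets may be unbounded and singular, and their curvature blows up as they degenerate within a family, so no quadratic correction exists. We shall nevertheless bound \eqref{eq:MA} uniformly over any definable family. For curves this reflects the finiteness of total curvature. For $k\geq2$ one has to follow separately the different rates at which $S$ bends in different directions, and we do this by induction on the dimension.

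\section{Main Section}
\subsection{Setup and Notation}
We fix an \emph{o-minimal structure} on the real field. This is a class of subsets of the spaces $\R^d$, called \emph{definable}, with the following properties. It contains the semialgebraic sets. It is closed under Boolean operations, products and projections. Its subsets of $\R$ are finite unions of points and intervals. A map is definable if its graph is. A \emph{definable family} of sets is the collection of fibres $S_t$ of a single definable subset of $\R^N\times\R^q$, and families of maps are defined through their graphs.

The examples to keep in mind are $\R_{\exp}$ \cite{wilkie} and $\R_{\mathrm{an},\exp}$ \cite{dmm}. The latter contains the exponential function and every real-analytic function restricted to a compact box inside its domain.

We use three standard facts. The first two are in \cite{vdd}, and the third is the quasi-convex decomposition of Kurdyka and Parusi\'nski \cite{kp}. All three hold uniformly in families: the objects produced again form definable families, and their number is bounded.
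\begin{enumerate}
\item[(O1)] \emph{Cell decomposition.} A definable set is a finite union of $C^1$ cells, on each of which a given definable map is $C^1$. In particular, definable maps are $C^1$ near almost every point of $\R^d$, definable sets agree with their interiors up to null sets, and discrete definable sets are finite.
\item[(O2)] \emph{Definable choice.} One may select a point, depending definably on $t$, from each non-empty member $S_t$ of a definable family.
\item[(O3)] A definable subset of $\R^d$ is a finite union of definable sets, in each of which any two points $x,y$ are joined by an arc of length at most $C_d|x-y|$.
\end{enumerate}

We write $A\lesssim B$ if $A\leq CB$, where $C$ depends only on the dimensions, the exponents and the definable families under discussion. It never depends on the member of a family. We put $P=\sum_jp_j$ and $k_j=n-n_j$, and $\omega_d$ is the volume of the unit ball of $\R^d$.

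Symmetric matrices are ordered as quadratic forms, and $A[v]=\langle Av,v\rangle$. We write $\det(A|_V)$ for the determinant of the restriction of this form to a subspace $V$, computed in an orthonormal basis. It equals $1$ if $V=\{0\}$. A subscript $\delta$ on a function denotes its mollification at scale $\delta$.

The following notion is a quantitative form of the delta-convexity of Hartman \cite{hartman} and Vesel\'y and Zaj\'i\v{c}ek \cite{vz}.

\begin{dfn}
A map $\gamma:\R^k\to\R^N$ is \emph{$K$-controlled} if it is $K$-Lipschitz and there is a $K$-Lipschitz convex function $c$ such that $c+\langle v,\gamma\rangle$ is convex whenever $|v|\leq1$.
\end{dfn}

Sums of controlled maps are controlled, and a map is controlled if its components are.

\subsection{Statements of Results}
For $\bB=(B_1,...,B_m)$, put
\begin{align*}
J(x)=\det\Big(\sum_jdB_j(x)^*dB_j(x)\Big)^{1/2},\qquad\chi(x)=J(x)\,\BL(\dB(x),\bp).
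\end{align*}
The number $\chi(x)$ measures how far the datum is from being degenerate at $x$. It is unchanged by a change of variables in $M$, and $\chi\geq1$ by \eqref{eq:lieb}. Where $\BL(\dB,\bp)=\infty$, our weights are understood to vanish. The main theorem of the paper is the following.

\begin{thm}[Global nonlinear Brascamp--Lieb inequality]\label{main}
Let $\bB:M\to\prod_j\R^{n_j}$ belong to a definable family of maps on open subsets of $\R^n$. Then, for all non-negative Borel functions $f_j$,
\begin{align}
\int_M\prod_{j=1}^mf_j(B_j(x))^{p_j}\frac{dx}{\chi(x)\,\BL(\dB(x),\bp)}\lesssim\prod_{j=1}^m\left(\int_{\R^{n_j}}f_j\right)^{p_j}.\label{eq:main}
\end{align}
\end{thm}

When $\chi$ is bounded, this is the conclusion of Theorem \ref{algthm} with no algebraic hypothesis. For Lipschitz maps it leads to a complete answer to the global problem, even if one allows perturbations that are not definable.

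\begin{cor}\label{criterion}
Assume \eqref{eq:scal}. Let $\bB:\R^n\to\prod_j\R^{n_j}$ be a finite sum of maps of the following kinds:
\begin{itemize}
\item definable Lipschitz maps;
\item maps that are $C^2$ away from the origin and positively homogeneous of degree one;
\item $C^2$ maps $E$ with $|D^2E(x)|\leq C(1+|x|)^{-1-\epsilon}$ for some $C,\epsilon>0$.
\end{itemize}
Then \eqref{eq:global} holds on an open set $M$ with a finite constant if and only if $\BL(\dB,\bp)\in L^\infty(M)$.
\end{cor}

Uniformity in families gives something new even for polynomials, since the degree disappears from the constant.

\begin{cor}\label{few}
Let $M=(0,\infty)^n$, and suppose that each component of each $B_j$ is a sum of at most $s$ monomials $cx^\alpha$, with $c\in\R$ and $\alpha\in\R^n$. Then \eqref{eq:main} holds with a constant depending only on $s$, the dimensions and $\bp$.
\end{cor}

Our second theorem is of Kakeya type and does not require \eqref{eq:scal}. For a tuple $\bV=(V_j)$ of $k_j$-dimensional subspaces of $\R^n$ and $R\geq1$, define
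\begin{align*}
\Lambda_R(\bV)=\sup\left\{\frac{(\det H)^{P-1}}{\prod_j\det(H|_{V_j})^{p_j}}:R^{-1}I\leq H\leq2I\right\}.
\end{align*}

\begin{thm}[Kakeya--Brascamp--Lieb inequality]\label{kakeya}
Let $P\geq1$. For each $j$, let $\mathbb{S}_j$ be a finite collection, with repetitions allowed, of members of a definable family of subsets of $\R^n$ of dimension at most $k_j$. Let $\mathcal{Q}$ be a collection of unit lattice cubes in $[-R,R]^n$. For $Q\in\mathcal{Q}$, choose any non-empty Borel sets $\mathcal{V}_j(Q)$ of $k_j$-dimensional subspaces, and put
\begin{align*}
N_j(Q)=\sum_{S\in\mathbb{S}_j}\Hm^{k_j}\{y\in S\cap Q:T_yS\in\mathcal{V}_j(Q)\},\qquad\Lambda(Q)=\sup_{\bV\in\prod_j\mathcal{V}_j(Q)}\Lambda_R(\bV).
\end{align*}
Then
\begin{align*}
\sum_{Q\in\mathcal{Q}}\frac{1}{\Lambda(Q)}\prod_{j=1}^mN_j(Q)^{p_j}\lesssim\prod_{j=1}^m(\#\mathbb{S}_j)^{p_j}.
\end{align*}
\end{thm}

Here cubes are half-open, and $T_yS$ exists $\Hm^{k_j}$-almost everywhere by (O1). The weight is interpreted by the next lemma, which is essentially known and is proved in the appendix. In it, $L_j$ is the orthogonal projection onto $V_j^\perp$.

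\begin{lem}\label{linalg}
\begin{enumerate}
\item For all $R\geq1$, we have $\Lambda_R(\bV)\leq\BL(\bL,\bp)^2$.
\item Let $\kappa\geq0$, and let $\mathcal{K}$ be a compact set of tuples, each of which satisfies
\begin{align}
\dim W\leq\kappa+\sum_{j=1}^mp_j\dim L_jW\quad\text{for all }W\leq\R^n.\label{eq:kappa}
\end{align}
Then $\Lambda_R\leq C_{\mathcal{K}}R^\kappa$ on a neighbourhood of $\mathcal{K}$ that is independent of $R$.
\end{enumerate}
\end{lem}

For uniformly transverse definable sets we therefore obtain the growth rate $R^\kappa$ with no further loss. With the least admissible $\kappa$, this rate is already optimal for parallel planes \cite{maldague}. The corresponding lossless results for algebraic varieties are those of \cite{zhang,zk}.

Since there is no loss, we may also pass to infinitesimal scales. This gives a quantitatively transverse counterpart, for definable sets, of the joints theorems of Guth and Katz \cite{gk} and Tidor, Yu and Zhao \cite{tyz}.

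\begin{cor}\label{joints}
Let the $\mathbb{S}_j$ be as in Theorem \ref{kakeya}, and let $\mathcal{K}$ be a compact set of tuples satisfying \eqref{eq:kappa} with $\kappa=0$. Let $X\subset\R^n$ be finite. For $x\in X$, let $\mathbb{S}_j(x)\subset\mathbb{S}_j$ consist of sets that contain $x$ and are $k_j$-dimensional $C^1$ manifolds near $x$. Suppose that $(T_xS_j)_{j=1}^m\in\mathcal{K}$ whenever $S_j\in\mathbb{S}_j(x)$ for all $j$. Then
\begin{align*}
\sum_{x\in X}\prod_{j=1}^m(\#\mathbb{S}_j(x))^{p_j}\lesssim_{\mathcal{K}}\prod_{j=1}^m(\#\mathbb{S}_j)^{p_j}.
\end{align*}
\end{cor}

For example, $N$ curves from a definable family in $\R^n$ have $O_\theta(N^{n/(n-1)})$ points at which $n$ of them meet with unit tangents of determinant at least $\theta$ in absolute value.

Our substitute for B\'ezout's theorem is the following estimate for \eqref{eq:MA}.

\begin{prop}\label{bezout}
Let $S$ belong to a definable family of subsets of $\R^N$ of dimension at most $k$. Then, for every smooth convex $1$-Lipschitz function $\phi$ on $\R^N$,
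\begin{align*}
\int_S\det\left(D^2\phi(y)|_{T_yS}\right)d\Hm^k(y)\lesssim1.
\end{align*}
\end{prop}

In one respect we fall short of the algebraic theory. The weight in \eqref{eq:main} is smaller than that of Theorem \ref{algthm} by the factor $\chi$, and correspondingly Lemma \ref{linalg}(1) involves the square of the Brascamp--Lieb constant. The same square appears in \cite{hj,bc}, and it is necessary for general curves \cite[Remark 4.5]{bc}. We do not know whether it can be removed for definable data. This has no effect on Corollaries \ref{criterion} and \ref{joints}.

\subsection{Reduction of Theorems \ref{main} and \ref{kakeya}}
We shall deduce the two theorems and Proposition \ref{bezout} from the following statement. We know of no published reference for it, and prove it in Section \ref{proofsection}.

\begin{prop}\label{control}
Every member of a definable family of $1$-Lipschitz functions $\R^n\to\R$ is $K$-controlled, with $K\lesssim1$.
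\end{prop}

We need three preliminary lemmas. The first is a well-known consequence of (O3).

\begin{lem}\label{graphs}
Let $S$ belong to a definable family of subsets of $\R^N$ of dimension at most $k$. Up to an $\Hm^k$-null set, $S$ is covered by $O(1)$ graphs, over coordinate $k$-planes, of $O(1)$-Lipschitz maps $h:\R^k\to\R^{N-k}$. These maps belong to a definable family.
\end{lem}
\begin{proof}
By (O1), after discarding a set of smaller dimension, we may assume that $S$ is a $k$-dimensional $C^1$ manifold. We may also assume, by splitting $S$ into finitely many pieces, that one fixed Pl\"ucker coordinate of $T_yS$ is the largest in absolute value at every point.

The projection of $S$ to the corresponding coordinate plane is then a local diffeomorphism, so its fibres are finite. Decomposing into cells, with these coordinates listed first, we may assume that $S$ is the graph of a $C^1$ map $h$ over an open set. The entries of $dh$ are ratios of Pl\"ucker coordinates, and so are bounded by $1$.

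By (O3), the domain of $h$ splits into $O(1)$ definable sets $D$ on which $h$ is $C$-Lipschitz. We extend each component $h_a$ from $D$ to $\R^k$ by the definable formula $\inf_{z\in D}(h_a(z)+C|\cdot-z|)$.
\end{proof}

The second comes from Brenier's theorem \cite{brenier} and McCann's change of variables formula \cite[Theorem 4.4]{mccann}, with the uniform measure on the unit ball as the target. See also \cite[Lemma 2.2]{hj}.

\begin{lem}\label{transport}
For every compactly supported probability density $f$ on $\R^d$, there is a convex $1$-Lipschitz function $\phi$ on $\R^d$ such that $\det D^2\phi\geq\omega_df$ almost everywhere.
\end{lem}

Here $D^2\phi$ is the Alexandrov Hessian. It is the density of the absolutely continuous part of the distributional Hessian, and it is the almost everywhere limit of $D^2\phi_\delta$.

\begin{lem}\label{mass}
Let $\gamma:\R^k\to\R^N$ be $K$-controlled, and let $\phi$ be smooth, convex and $1$-Lipschitz on $\R^N$. Then
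\begin{align*}
\int_{\R^k}\det\left(d\gamma^*\,D^2\phi(\gamma)\,d\gamma\right)\leq\omega_k(2K)^k.
\end{align*}
\end{lem}
\begin{proof}
Let $c$ control $\gamma$, so that $c_\delta$ controls $\gamma_\delta$, and put $\psi=\phi\circ\gamma_\delta+c_\delta$. At a point $u$, with $v=\nabla\phi(\gamma_\delta(u))$ held fixed, the chain rule gives
\begin{align*}
D^2\psi=d\gamma_\delta^*\,D^2\phi(\gamma_\delta)\,d\gamma_\delta+D^2\left(c_\delta+\langle v,\gamma_\delta\rangle\right)\geq d\gamma_\delta^*\,D^2\phi(\gamma_\delta)\,d\gamma_\delta.
\end{align*}
Thus $\psi$ is convex, and it is $2K$-Lipschitz. Its gradient is injective on the set where $\det D^2\psi>0$, so $\int\det D^2\psi\leq\omega_k(2K)^k$. Since $d\gamma_\delta\to d\gamma$ almost everywhere, Fatou's lemma completes the proof.
\end{proof}

With this in hand, Barthe's argument applies to any controlled datum.

\begin{lem}\label{barthe}
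If $\bB:\R^n\to\prod_j\R^{n_j}$ is $K$-controlled, then
\begin{align*}
\int_{\R^n}\prod_{j=1}^mf_j(B_j(x))^{p_j}\frac{dx}{\BL(\dB(x),\bp)^2}\lesssim K^n\prod_{j=1}^m\left(\int_{\R^{n_j}}f_j\right)^{p_j}.
\end{align*}
\end{lem}
\begin{proof}
Let $E$ be the set on which $\dB$ exists and $\BL(\dB,\bp)<\infty$. Each $dB_j$ is surjective on $E$. By the coarea formula, the preimage under $B_j$ of a null set therefore meets $E$ in a null set.

By monotone convergence and homogeneity, we may assume that each $f_j$ is a compactly supported probability density. Let $\phi_j$ be given by Lemma \ref{transport}. Apply Lemma \ref{mass} to $\bB$ and the function $P^{-1}\sum_jp_j(\phi_j)_\delta(y_j)$, and let $\delta\to0$. Writing $A_j=D^2\phi_j\circ B_j$, we obtain from Fatou's lemma that
\begin{align*}
\int_E\det\Big(\sum_{j=1}^mp_j\,dB_j^*A_j\,dB_j\Big)\lesssim K^n.
\end{align*}
By \eqref{eq:lieb}, the integrand is at least $\BL(\dB,\bp)^{-2}\prod_j(\det A_j)^{p_j}$. Finally, $\det A_j\geq\omega_{n_j}f_j\circ B_j$ almost everywhere on $E$.
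\end{proof}

\begin{proof}[Proof of Theorem \ref{main} given Proposition \ref{control}.]
Let $M^*$ be the definable set of points near which $\bB$ is a $C^1$ immersion. The integrand in \eqref{eq:main} vanishes almost everywhere outside $M^*$. The fibres of $\bB|_{M^*}$ are discrete, so they have $O(1)$ elements. By Lemma \ref{graphs} and Proposition \ref{control}, the image $\bB(M^*)$ is covered, up to an $\Hm^n$-null set, by $O(1)$ graphs. Each graph is parametrised by an $O(1)$-controlled map $\gamma=(\gamma_1,...,\gamma_m)$, whose Jacobian satisfies $J_\gamma\geq1$.

For an $n$-dimensional subspace $T\leq\prod_j\R^{n_j}$, let $\chi(T)$ be the Brascamp--Lieb constant of the projections $T\to\R^{n_j}$. Then $\chi(x)=\chi(\dB(x)\R^n)$, and the measure in \eqref{eq:main} is $\chi(x)^{-2}J(x)\,dx$. Two rectifiable sets have the same tangent plane at almost every common point. Two applications of the area formula therefore bound the left-hand side of \eqref{eq:main} by a constant multiple of
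\begin{align*}
\sum_\gamma\int_{\gamma(\R^n)}\prod_{j=1}^mf_j(y_j)^{p_j}\frac{d\Hm^n(y)}{\chi(T_y\gamma(\R^n))^2}=\sum_\gamma\int_{\R^n}\prod_{j=1}^mf_j(\gamma_j(u))^{p_j}\frac{du}{J_\gamma(u)\,\BL(d\gamma(u),\bp)^2}.
\end{align*}
The theorem now follows from Lemma \ref{barthe}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bezout} given Proposition \ref{control}.]
If $k=0$, then $S$ has $O(1)$ elements. Otherwise, as above, we may replace $S$ by a graph parametrised by an $O(1)$-controlled map $\gamma$ with $J_\gamma\geq1$. Almost everywhere, with $T=d\gamma\,\R^k$, we have
\begin{align*}
J_\gamma\det(D^2\phi|_T)\leq J_\gamma^2\det(D^2\phi|_T)=\det(d\gamma^*\,D^2\phi\,d\gamma).
\end{align*}
The area formula and Lemma \ref{mass} give the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kakeya} given Proposition \ref{bezout}.]
Put $a_Q=\Lambda(Q)^{-1}\prod_jN_j(Q)^{p_j}$ and $a=\sum_Qa_Q$. This sum is finite by Lemma \ref{graphs}, and we may assume that it is positive. Let $\mu(Q)=a_Q/a$, and apply Lemma \ref{transport} to the density $\sum_Q\mu(Q)\mathbf{1}_Q$ to obtain a function $\phi_0$. Since $\det^{1/n}$ is concave on non-negative matrices,
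\begin{align*}
G_Q:=\int_QD^2\phi_0\quad\text{satisfies}\quad\det G_Q\geq\omega_n\mu(Q).
\end{align*}

Fix a smooth compactly supported probability density $\eta$ that is positive on $[-1,1]^n$. For $y\in Q$ we have $G_Q\lesssim D^2(\phi_0*\eta)(y)\lesssim I$, the second bound holding because $\phi_0$ is $1$-Lipschitz. In particular $G_Q\leq C_0I$ with $C_0\lesssim1$. Define
\begin{align*}
H_Q=C_0^{-1}G_Q+R^{-1}I,\qquad\phi(y)=\tfrac12\left(\phi_0*\eta(y)+\sqrt{R^2+|y|^2}\right).
\end{align*}
The function $\phi$ is smooth, convex and $1$-Lipschitz. The Hessian of the square root is $\gtrsim R^{-1}I$ on $[-R,R]^n$. Hence
\begin{align*}
R^{-1}I\leq H_Q\leq2I,\qquad\det H_Q\gtrsim\mu(Q),\qquad H_Q\lesssim D^2\phi(y)\quad\text{for }y\in Q.
\end{align*}

Let $w_j(Q)=\inf\{\det(H_Q|_V):V\in\mathcal{V}_j(Q)\}$. The last of these bounds and Proposition \ref{bezout} give
\begin{align}
\sum_Qw_j(Q)N_j(Q)\lesssim\sum_{S\in\mathbb{S}_j}\int_S\det(D^2\phi|_{T_yS})\,d\Hm^{k_j}\lesssim\#\mathbb{S}_j.\label{eq:budget}
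\end{align}
The first two bounds and the definition of $\Lambda(Q)$ give $\mu(Q)^{P-1}\lesssim\Lambda(Q)\prod_jw_j(Q)^{p_j}$ whenever $\mu(Q)>0$. Multiplying by $a_Q=a\mu(Q)$ and taking $P$th roots, we find that
\begin{align*}
a^{1/P}\mu(Q)\lesssim\prod_{j=1}^m\left(w_j(Q)N_j(Q)\right)^{p_j/P}.
\end{align*}
We sum over $Q$ and apply H\"older's inequality and \eqref{eq:budget}. This yields $a\lesssim\prod_j(\#\mathbb{S}_j)^{p_j}$.
\end{proof}

It remains to prove Proposition \ref{control}. We shall do so by constructing convex functions with a prescribed lower bound on the Hessian, and we first collect the tools for this.

\section{Convex Lemmas}
Let $A$ be a Radon measure on $\R^n$ with values in the non-negative symmetric matrices. We define $\Vert A\Vert_\cvx\in[0,\infty]$ to be the infimum of the Lipschitz constants of the convex functions $c$ whose distributional Hessian satisfies $D^2c\geq A$. This quantity is monotone, subadditive and positively homogeneous. We identify a matrix-valued function with the corresponding absolutely continuous measure.

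\begin{lem}\label{closed}
The set $\mathcal{C}_K=\{A:\Vert A\Vert_\cvx\leq K\}$ is convex, has locally uniformly bounded mass, and is closed in the weak topology given by compactly supported continuous test fields. Consequently it contains increasing limits of its elements, and averages of measurable families of its elements.
\end{lem}
\begin{proof}
If $D^2c\geq A$ and $\zeta\geq0$ is a test function, then $\int\zeta\,d(\operatorname{tr}A)\leq\operatorname{Lip}(c)\int|\nabla\zeta|$. This bounds the mass locally.

For closedness, normalise the convex functions to vanish at the origin and use the Arzel\`a--Ascoli theorem. The inequality $D^2c\geq A$ passes to the limit in the sense of distributions.

Finally, if an average lay outside the closed convex set $\mathcal{C}_K$, then the Hahn--Banach theorem would separate it from $\mathcal{C}_K$ by a test field. This is impossible, since pairing with a test field commutes with averaging.
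\end{proof}

The induction will concern the following two statements.
\begin{enumerate}
\item[$(\mathrm{C}_n)$] Proposition \ref{control} holds in dimension $n$.
\item[$(\mathrm{D}_n)$] For every $N$ and every definable family of maps $F:\R^n\to[-1,1]^N$,
\begin{align*}
\Vert(dF^*dF)^{1/2}\Vert_\cvx\lesssim1.
\end{align*}
\end{enumerate}
The maps in $(\mathrm{D}_n)$ need not be continuous, and $dF$ denotes the derivative that exists almost everywhere.

\begin{lem}\label{DtoC}
$(\mathrm{D}_n)$ implies $(\mathrm{C}_n)$.
\end{lem}
\begin{proof}
Let $h$ be $1$-Lipschitz. We use the regularisation of Lasry and Lions \cite{ll}, which has the advantage of being definable:
\begin{align*}
u^\epsilon(y)=\inf_z\Big(h(z)+\frac{|y-z|^2}{4\epsilon}\Big),\qquad h^\epsilon(x)=\sup_y\Big(u^\epsilon(y)-\frac{|x-y|^2}{2\epsilon}\Big).
\end{align*}
The function $h^\epsilon$ is $1$-Lipschitz, and $|h^\epsilon-h|\leq\epsilon$. Moreover $h^\epsilon+|x|^2/2\epsilon$ is convex, being a supremum of affine functions. On the other hand,
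\begin{align*}
h^\epsilon(x)-\frac{|x|^2}{2\epsilon}=\sup_y\Big(u^\epsilon(y)-\frac{|y|^2}{4\epsilon}-\frac{|y-2x|^2}{4\epsilon}\Big)
\end{align*}
is concave, since the expression in brackets is jointly concave in $(x,y)$. Hence $h^\epsilon$ is $C^{1,1}$.

The maps $F=\nabla h^\epsilon$ form a definable family, with $\epsilon$ as an additional parameter, and $\pm D^2h^\epsilon\leq(dF^*dF)^{1/2}$. By $(\mathrm{D}_n)$, there are convex functions $c^\epsilon$ such that $c^\epsilon\pm h^\epsilon$ are convex, with Lipschitz constants bounded independently of $\epsilon$. We normalise $c^\epsilon(0)=0$ and pass to a locally uniform limit along a sequence $\epsilon\to0$.
\end{proof}

The next lemma deals with the direction in which a map varies most quickly.

\begin{lem}\label{level}
Assume $(\mathrm{C}_{n-1})$. If $u:\R^n\to[-1,1]$ belongs to a definable family, then
\begin{align*}
\left\Vert\frac{\nabla u\otimes\nabla u}{|\nabla u|}\right\Vert_\cvx\lesssim1,
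\end{align*}
where the quotient is taken to be zero when $\nabla u=0$.
\end{lem}
\begin{proof}
For a rectifiable hypersurface $S$ with unit normal $\nu$, put $A_S=\nu\otimes\nu\,\Hm^{n-1}|_S$. Suppose first that $S$ is the graph $x_n=h(x')$, where $h$ belongs to a definable family of $O(1)$-Lipschitz functions on $\R^{n-1}$. By $(\mathrm{C}_{n-1})$, there is an $O(1)$-Lipschitz function $c$ such that $c\pm h$ are convex. Let $\theta(t)=\sqrt{t^2+\epsilon^2}$, and put
\begin{align*}
\psi(x)=\theta(x_n-h_\delta(x'))+c_\delta(x'),\qquad w_\delta=(-\nabla h_\delta,1).
\end{align*}
Then $\psi$ is $O(1)$-Lipschitz. Since $|\theta'|\leq1$,
\begin{align*}
D^2\psi=\theta''\,w_\delta\otimes w_\delta+\left(D^2c_\delta-\theta'D^2h_\delta\right)\geq\theta''(x_n-h_\delta(x'))\,w_\delta\otimes w_\delta.
\end{align*}
Let $\delta\to0$ and then $\epsilon\to0$. As $\int\theta''=2$, the right-hand side converges weakly to $2\sqrt{1+|\nabla h|^2}\,A_S$. Lemma \ref{closed} shows that $\Vert A_S\Vert_\cvx\lesssim1$. By Lemma \ref{graphs}, the same bound holds throughout any definable family of hypersurfaces.

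Now let $U$ be the set of points near which $u$ is $C^1$ with non-zero gradient. The level sets $S_t=\{x\in U:u(x)=t\}$ form a definable family of hypersurfaces. The coarea formula gives
\begin{align*}
\frac{\nabla u\otimes\nabla u}{|\nabla u|}\,dx=\int_{-1}^1A_{S_t}\,dt,
\end{align*}
and Lemma \ref{closed} applies once more.
\end{proof}

Applied to the components of $F$, this lemma controls $G/|G|^{1/2}$, where $G=dF^*dF$ and $|G|$ is the operator norm. That matrix is comparable to $G^{1/2}$ in the top eigendirection, but may be far smaller in the others. The remainder is governed by a Schur complement.

\begin{lem}\label{schur}
Let $G\neq0$ be a non-negative symmetric $n\times n$ matrix whose largest diagonal entry is $G_{nn}$. Define the non-negative matrix $\widehat{G}$ by $\widehat{G}[v]=\min_{t\in\R}G[v+te_n]$. Then
\begin{align*}
G^{1/2}\lesssim\frac{G}{|G|^{1/2}}+\widehat{G}^{1/2}.
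\end{align*}
\end{lem}
\begin{proof}
For any non-negative $A$, diagonalisation shows that
\begin{align}
A^{1/2}[v]=\frac2\pi\int_0^\infty K_A(t,v)\,dt,\qquad K_A(t,v):=\min_w\left(|v-w|^2+t^{-2}A[w]\right).\label{eq:K}
\end{align}
Let $\sigma=|G|^{1/2}$, so that $G_{nn}\geq\sigma^2/n$. Define $Tw=w-G_{nn}^{-1}\langle Gw,e_n\rangle e_n$. Then $G[Tw]=\widehat{G}[w]$, and the Cauchy--Schwarz inequality gives
\begin{align*}
|w-Tw|^2\leq\frac{G[w]}{G_{nn}}\leq\frac{nG[w]}{\sigma^2}\leq n|w|^2.
\end{align*}
In particular $|T|\lesssim1$. We use $Tw$ as a competitor in the definition of $K_G$, noting that $|v-Tw|\leq|v-Tv|+|T||v-w|$. This gives
\begin{align*}
K_G(t,v)\lesssim\sigma^{-2}G[v]+K_{\widehat{G}}(t,v).
\end{align*}
We use this bound for $t\leq\sigma$, and the trivial bound $K_G(t,v)\leq t^{-2}G[v]$ for $t>\sigma$. Integrating in $t$ proves the lemma.
\end{proof}

Formula \eqref{eq:K} also shows that the square root is monotone on non-negative matrices. Our last lemma, a familiar maximal volume argument, replaces a supremum of quadratic forms by a sum of boundedly many of them.

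\begin{lem}\label{select}
Every non-empty bounded set $\mathcal{A}$ of non-negative symmetric $d\times d$ matrices contains elements $A_1,...,A_d$ such that $A\leq4d\sum_{a=1}^dA_a$ for all $A\in\mathcal{A}$.
\end{lem}
\begin{proof}
Let $E=\{A^{1/2}\omega:A\in\mathcal{A},\,|\omega|\leq1\}$, and let $r$ be the dimension of its span. We may assume that $r\geq1$. Choose $v_a=A_a^{1/2}\omega_a\in E$, for $1\leq a\leq r$, such that $|v_1\wedge\dots\wedge v_r|$ is at least half of its supremum. By Cramer's rule, every $v\in E$ equals $\sum_a\lambda_av_a$ with $|\lambda_a|\leq2$. Hence, for all $\xi$,
\begin{align*}
\langle v,\xi\rangle^2\leq4r\sum_{a=1}^r\langle v_a,\xi\rangle^2\leq4r\sum_{a=1}^rA_a[\xi].
\end{align*}
Since $A[\xi]=\sup_{|\omega|\leq1}\langle A^{1/2}\omega,\xi\rangle^2$, this proves the claim. The remaining $A_a$ may be chosen arbitrarily.
\end{proof}

\section{Proof of Proposition \ref{control}}\label{proofsection}
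By Lemma \ref{DtoC}, it is enough to prove $(\mathrm{D}_n)$ for all $n$. The strategy is to treat the direction of fastest variation with Lemma \ref{level}. In the remaining directions, we compare $F$ with its restrictions to a few definable hypersurfaces, chosen to pass through the worst points of each line. These hypersurfaces need not be Lipschitz, because the Schur complement does not see their slope.

\begin{proof}
Both $(\mathrm{C}_0)$ and $(\mathrm{D}_0)$ are trivial. Let $n\geq1$ and assume $(\mathrm{D}_{n-1})$, so that $(\mathrm{C}_{n-1})$ also holds. Let $F:\R^n\to[-1,1]^N$ belong to a definable family. Let $U$ be the open definable set, of full measure, on which $F$ is locally $C^1$, and put $G=dF^*dF$ on $U$.

For $\lambda>0$, consider
\begin{align*}
\Omega=\{x\in U:0<|G(x)|\leq\lambda,\ G_{nn}(x)=\max_iG_{ii}(x)\}.
\end{align*}
We regard $\lambda$ as an additional parameter of the family, so that no implicit constant depends on it. We claim that
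\begin{align}
\Vert\mathbf{1}_\Omega G^{1/2}\Vert_\cvx\lesssim1.\label{eq:claim}
\end{align}
Granting this, we may let $\lambda\to\infty$ by Lemma \ref{closed}. Adding the analogous bounds for the other coordinate directions then gives $(\mathrm{D}_n)$.

By Lemma \ref{schur}, it suffices to bound $\mathbf{1}_\Omega G/|G|^{1/2}$ and $\mathbf{1}_\Omega\widehat{G}^{1/2}$ separately. Each component $F_b$ of $F$ satisfies $|\nabla F_b|\leq|G|^{1/2}$. Hence
\begin{align*}
\frac{G}{|G|^{1/2}}=\sum_{b=1}^N\frac{\nabla F_b\otimes\nabla F_b}{|G|^{1/2}}\leq\sum_{b=1}^N\frac{\nabla F_b\otimes\nabla F_b}{|\nabla F_b|},
\end{align*}
and the first term is bounded by Lemma \ref{level}.

We turn to the second term, which vanishes if $n=1$. Since $\widehat{G}e_n=0$, we may regard $\widehat{G}$ as a form on $\R^{n-1}$. Let $\Omega'\subset\R^{n-1}$ be the projection of $\Omega$. For $x'\in\Omega'$, the forms $\widehat{G}(x',t)$ with $(x',t)\in\Omega$ are bounded by $\lambda I$. By Lemma \ref{select}, there are $t_1,...,t_{n-1}$, with $(x',t_a)\in\Omega$, such that
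\begin{align}
\widehat{G}(x',t)\leq4n\sum_{a=1}^{n-1}\widehat{G}(x',t_a)\quad\text{whenever }(x',t)\in\Omega.\label{eq:select}
\end{align}
This is a definable condition on $(x',t_1,...,t_{n-1})$ and the parameters. By (O2), we may take the $t_a$ to be definable functions of $x'$ and the parameters.

Define $\widetilde{F}:\R^{n-1}\to[-1,1]^{N(n-1)}$ by
\begin{align*}
\widetilde{F}(x')=\big(F(x',t_a(x'))\big)_{a=1}^{n-1}\quad\text{for }x'\in\Omega',
\end{align*}
and by $\widetilde{F}=0$ elsewhere. These maps form a definable family. Almost every $x'\in\Omega'$ is an interior point at which the $t_a$ are differentiable. Since $(x',t_a(x'))\in U$, the chain rule applies at such a point. For $\widetilde{G}=d\widetilde{F}^*d\widetilde{F}$ and $\xi\in\R^{n-1}$, it gives
\begin{align*}
\widetilde{G}(x')[\xi]=\sum_{a=1}^{n-1}G(x',t_a)\big[\xi+dt_a(\xi)e_n\big]\geq\sum_{a=1}^{n-1}\widehat{G}(x',t_a)[\xi].
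\end{align*}
Together with \eqref{eq:select} and the monotonicity of the square root, this shows that
\begin{align*}
\widehat{G}(x)^{1/2}\leq2\sqrt{n}\,\widetilde{G}(x')^{1/2}\quad\text{for almost every }x\in\Omega.
\end{align*}

By $(\mathrm{D}_{n-1})$, there is an $O(1)$-Lipschitz convex function $c$ on $\R^{n-1}$ with $D^2c\geq\widetilde{G}^{1/2}$. The function $x\mapsto2\sqrt{n}\,c(x')$ then shows that $\Vert\mathbf{1}_\Omega\widehat{G}^{1/2}\Vert_\cvx\lesssim1$. This proves \eqref{eq:claim} and closes the induction.
\end{proof}

\section{Proof of Corollaries \ref{criterion}, \ref{few} and \ref{joints}}
\begin{proof}[Proof of Corollary \ref{criterion}.]
We first check that each of the three kinds of map is controlled. For the first kind this is Proposition \ref{control}.

Let $E$ be of the second kind. It is Lipschitz, and if $n=1$ it is piecewise linear, hence definable. Suppose that $n\geq2$. The Hessian of each component of $E$ annihilates the radial direction and is $O(1/|x|)$. For large $C$, the functions $C|x|+\langle v,E\rangle$ with $|v|\leq1$ therefore have non-negative Hessian away from the origin. They are convex on every line that misses the origin, and by continuity on all lines.

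A map of the third kind is Lipschitz, as one sees by integrating its Hessian along rays. It is controlled by a multiple of the Lipschitz function
\begin{align*}
c(x)=\int_0^{|x|}\int_0^r(1+s)^{-1-\epsilon}\,ds\,dr,
\end{align*}
whose Hessian is at least $(1+|x|)^{-1-\epsilon}I$.

Thus $\bB$ is controlled. If $\BL(\dB,\bp)\in L^\infty(M)$, then \eqref{eq:global} follows from Lemma \ref{barthe}.

Conversely, suppose that \eqref{eq:global} holds with constant $C$, and let $\bB$ be differentiable at $x_0\in M$. Given positive definite matrices $A_j$, take
\begin{align*}
f_j(y)=\exp\left(-\pi r^{-2}A_j[y-B_j(x_0)]\right),
\end{align*}
and substitute $x=x_0+rz$. The powers of $r$ cancel by \eqref{eq:scal}. Letting $r\to0$ and using Fatou's lemma and \eqref{eq:lieb}, we find that $\BL(\dB(x_0),\bp)\leq C$. This holds for almost every $x_0$, by Rademacher's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{few}.]
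We have $cx^\alpha=c\exp(\sum_i\alpha_i\log x_i)$. With the coefficients and exponents as parameters, the maps in question therefore form a single family definable in $\R_{\exp}$. This structure is o-minimal \cite{wilkie}, so Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{joints}.]
Taking $W$ to be a line in \eqref{eq:kappa} shows that $P\geq1$. We may assume that every $\mathbb{S}_j(x)$ is non-empty. By Lemma \ref{linalg}(2), there is an $\epsilon>0$ such that $\Lambda_R(\bV)\lesssim_{\mathcal{K}}1$ for all $R$, whenever each $V_j$ is within $\epsilon$ of the corresponding entry of a tuple in $\mathcal{K}$.

Apply the map $y\mapsto\lambda y+z$ to the whole configuration, where $\lambda$ is large and $z\in[0,1)^n$. The images of the sets again belong to definable families, with $\lambda$ and $z$ as additional parameters. Call $x\in X$ \emph{central} if its image lies in the concentric half-size copy of the lattice cube $Q_x$ containing it. By averaging, we may choose $z$ so that the central points contribute at least $2^{-n}$ of the sum to be estimated.

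Let $\mathcal{V}_j(Q_x)$ be the $\epsilon$-neighbourhood of $\{T_xS:S\in\mathbb{S}_j(x)\}$. If $\lambda$ is large enough, then the cubes $Q_x$ are distinct. Moreover, for central $x$, the image of each $S\in\mathbb{S}_j(x)$ has a portion of measure $\gtrsim1$ in $Q_x$ on which its tangent planes lie in $\mathcal{V}_j(Q_x)$. Thus $N_j(Q_x)\gtrsim\#\mathbb{S}_j(x)$ and $\Lambda(Q_x)\lesssim_{\mathcal{K}}1$. We conclude by applying Theorem \ref{kakeya} to the cubes of the central points, with $R$ large enough to contain them.
\end{proof}

\section{Appendix: a Linear-Algebraic Lemma}
We prove Lemma \ref{linalg}. The first part is \cite[Lemma 2.1]{hj}, and the second follows the greedy argument of \cite{bcct,bbfl}.

\begin{proof}
Let $H$ be positive definite and put $\Sigma=H^{-1}$. We regard $L_j$ as a map onto $V_j^\perp$. Jacobi's identity for complementary minors gives $\det(H|_{V_j})=\det H\cdot\det(L_j\Sigma L_j^*)$. Hence
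\begin{align}
\frac{(\det H)^{P-1}}{\prod_j\det(H|_{V_j})^{p_j}}=\frac{\det\Sigma}{\prod_j\det(L_j\Sigma L_j^*)^{p_j}}.\label{eq:ratio}
\end{align}

For (1) we may assume \eqref{eq:scal}, since otherwise $\BL(\bL,\bp)=\infty$. Take $A_j=(L_j\Sigma L_j^*)^{-1}$ and $Z=\sum_jp_jL_j^*A_jL_j$. Then $\operatorname{tr}(\Sigma Z)=n$, so $\det\Sigma\det Z\leq1$ by the arithmetic-geometric mean inequality. By \eqref{eq:lieb}, the ratio \eqref{eq:ratio} is at most $\BL(\bL,\bp)^2$.

For (2), call a tuple of sets $I_j\subset\{1,...,n\}$ \emph{admissible} if $\#I_j=n_j$ for each $j$ and
\begin{align*}
\sum_{j=1}^mp_j\,\#(I_j\cap\{1,...,l\})\geq l-\kappa\quad\text{for }1\leq l\leq n.
\end{align*}
Let $\bV\in\mathcal{K}$, and let $e_1,...,e_n$ be an orthonormal basis. Put $i$ in $I_j$ when $L_je_i$ is not in the span of $L_je_1,...,L_je_{i-1}$. This tuple is admissible by \eqref{eq:kappa}, and $\bigwedge_{i\in I_j}L_je_i\neq0$. The continuous function
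\begin{align*}
(\bV,e)\mapsto\max_{(I_j)\text{ admissible}}\ \min_j\Big|\bigwedge_{i\in I_j}L_je_i\Big|
\end{align*}
is therefore positive on the compact set $\mathcal{K}\times O(n)$. So it is bounded below by some $c>0$ for all $\bV$ in a neighbourhood of $\mathcal{K}$ and all $e$.

Take such a $\bV$, and suppose that $R^{-1}I\leq H\leq2I$. Let $e$ be an eigenbasis of $\Sigma$, with eigenvalues $R\geq\sigma_1\geq\dots\geq\sigma_n\geq\sigma_{n+1}:=1/2$. By the Cauchy--Binet formula, there is an admissible tuple with $\det(L_j\Sigma L_j^*)\geq c^2\prod_{i\in I_j}\sigma_i$ for every $j$. Summing by parts in the exponents, we bound \eqref{eq:ratio} by a constant multiple of
\begin{align*}
\prod_{l=1}^n\left(\frac{\sigma_l}{\sigma_{l+1}}\right)^{l-\sum_jp_j\#(I_j\cap\{1,...,l\})}\leq\left(\frac{\sigma_1}{\sigma_{n+1}}\right)^\kappa\leq(2R)^\kappa.\qquad\qedhere
\end{align*}
\end{proof}

\end{document}
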